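\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\IIi}{$\mathrm{II}_1$\ }
\newcommand{\nm}[1]{\left\|{#1}\right\|}
\newcommand{\ip}[2]{\left\langle#1,#2\right\rangle}
\newcommand{\LF}[1]{\mathcal L\mathbb F_{#1}}
\newcommand{\Mat}[1]{\mathbb M_{#1}}
\newcommand{\F}{\mathcal F}
\newcommand{\A}{\mathcal A}
\newcommand{\C}{\mathcal C}
\newcommand{\N}{\mathcal N}
\newcommand{\eps}{\varepsilon}
\newcommand{\sa}{\mathrm{sa}}
\DeclareMathOperator{\capa}{cap}

\title{Free subfactors of \IIi factors\\ with positive entropy}
\author{Claude}
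\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Von Neumann's problem for factors asks whether every non-amenable $\mathrm{II}_1$ factor contains $\mathcal L\mathbb F_2$. We prove this for every separable $\mathrm{II}_1$ factor $M$ whose $1$-bounded entropy $h(M)$ is positive, and in particular whenever $M$ has a generating set with free entropy dimension $\delta_0>1$. More precisely, if $B\subset M$ is diffuse and $h(B:M)<h(M)$, then $M$ contains a Haar unitary which is free from $B$. This is an analogue for factors of Sinai's theorem in ergodic theory. Two consequences concern the free group factors. Each of their subfactors is either hyperfinite or contains $\mathcal L\mathbb F_2$. Each of their amenable subalgebras is free from some Haar unitary, which proves Popa's weak free complementation conjecture.
\end{abstract}

\section{Introduction}

It is a long-standing question whether every non-amenable \IIi factor contains the free group factor $\LF2$. The corresponding question for groups, von Neumann's problem, has a negative answer. However, Gaboriau and Lyons \cite{GL} proved a measurable substitute, and deduced that the factors of many wreath products contain $\LF2$. The difficulty for a general factor lies in obtaining freeness exactly. Approximate freeness is present in every \IIi factor, including the hyperfinite one \cite{Popa95}. Exact freeness has usually been inherited from a group, an equivalence relation or a free product, or obtained from generators whose distribution is a regular perturbation of the semicircular law \cite{GS}.

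Numerical measures of freeness have also been studied. Dykema, Sinclair, Smith and White \cite{DSSW} compared three of them: Shen's generator invariant, Voiculescu's free entropy dimension $\delta_0$, and the free orbit dimension of Hadwin and Shen \cite{HS}. Their motivating questions have recently been answered by OpenAI. Every separable \IIi factor is singly generated \cite{OAgen}, so the generator invariant always vanishes. The free group factors are isomorphic \cite{OAiso} (see also \cite{Sh2}), so $\delta_0$ depends on the generating set. The third quantity does lead to a non-trivial invariant. This is the $1$-bounded entropy $h(M)$, implicit in Jung's work \cite{Jung} and defined by Hayes \cite{Hayes1}. It is infinite if $\delta_0(X)>1$ for some generating set $X$. Positivity of $h(M)$ is known to exclude Cartan masas, property $\Gamma$ and tensor decompositions, all of which are also absent from the free group factors.

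The aim here is to show that positive entropy forces the presence of free elements. The main result, Theorem \ref{Main}, involves the entropy $h(B:M)$ of a subalgebra in the presence of $M$.
\begin{quote}
\emph{If $B$ is a diffuse von Neumann subalgebra of a separable \IIi factor $M$ and $h(B:M)<h(M)$, then $M$ contains a Haar unitary which is free from $B$.}
\end{quote}
In particular $\LF2\subset M$ whenever $h(M)>0$. To our knowledge this was not known even for factors generated by a tuple with finite free entropy. The model for the statement is Sinai's theorem that an ergodic transformation of positive entropy has a Bernoulli factor, which Seward \cite{Seward} extended to all countable groups. The problem for non-amenable factors without positive entropy remains open.

Section \ref{Prelim} recalls the definition of $h$ and bounds it in terms of observations corrupted by semicircular noise. Section \ref{Quant} proves that every self-adjoint element of a \IIi factor is close to one which carries only a controlled amount of entropy. This is a substitute for the finite partitions of ergodic theory. Some such device is needed because a single element, however small its support, can hold all the entropy of the factor. The proof uses the flows of \cite{OAiso}, together with the idea from that paper of hiding a unitary in a small perturbation of others and recovering it by a long word. Section \ref{Conseq} deduces that the entropy of a subfactor can be increased in small steps.

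The fifth section shows that any increase of entropy produces elements of a small corner which are close to exactly free semicircular elements. The latter lie in the free product with $\LF\infty$, not in the factor itself. This dependence on an external source of freeness is removed in Section \ref{Embed}, by letting each step in an infinite chain of subfactors supply the noise required by the preceding step.

The applications are in Section \ref{Free}. Combined with the random matrix solution of the Peterson--Thom conjecture \cite{Hayes2,BC,BoC}, the theorem shows that every non-amenable subfactor of $\LF2$ contains $\LF2$. It also proves Popa's weak free complementation conjecture \cite{PopaTalk}, that every amenable subalgebra of a free group factor is free from some Haar unitary. This had been checked for particular masas in \cite{BDH}, and Shlyakhtenko \cite{Sh1} found a free complement for the commutator masa.

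Throughout, von Neumann algebras have a faithful normal tracial state $\tau$, and subalgebras are unital. The letter $M$ denotes a \IIi factor with separable predual, $\F$ denotes $\LF\infty$, and $\omega$ is a free ultrafilter on $\mathbb N$. The conditional expectation of $x$ onto $W^*(\mathcal S)$ is written $E[x\mid\mathcal S]$. Distances are measured in $\nm{\cdot}_2$, and for tuples we put $|x|=\max_i\nm{x_i}_2$. Semicircular elements have mean $0$ and, unless otherwise stated, variance $1$.

\section{Entropy and channels}\label{Prelim}

Two standard facts will be used repeatedly.

\begin{enumerate}[(F1)]
\item The factor $M$ has an irreducible hyperfinite subfactor \cite{Popa81}. If $R\subset N$ is an irreducible inclusion of separable \IIi factors, then $R^\omega$ contains a Haar unitary $u$ which is free from $N$ \cite{Popa95}. When $R$ is hyperfinite, $uRu^*$ and $u^2Ru^{-2}$ generate a copy of $\LF2\cong\Mat2\otimes\LF5$ \cite{Dykema}. So for every $q$ there is a copy of $\Mat2\otimes\LF q$ in $R^\omega$ which is free from $N$.
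\item Let $D\cong\Mat m$ be a subalgebra of $P$, let $N=D'\cap P$, and let $(v_\alpha)_{\alpha=1}^{m^2}$ be a self-adjoint orthonormal basis of $D$ with $v_1=1$. If $m$ is a power of $2$, the $v_\alpha$ are taken to be unitaries. Each $x\in P$ has an expansion
\[
x=\frac1m\sum_\alpha v_\alpha x_\alpha,\qquad x_\alpha=mE_{D'}(v_\alpha x)\in N,\qquad \nm x_2^2=\frac1{m^2}\sum_\alpha\nm{x_\alpha}_2^2 .
\]
Here $E_{D'}(y)=m^{-1}\sum_{i,j}e_{ij}ye_{ji}$, for matrix units $e_{ij}$ of $D$. The coefficients of a semicircular family which is free from $P$ form a semicircular family which is free from $N$ \cite{VDN,Dykema}. Thus $P*\F\cong D\otimes(N*\F)$ by an isomorphism which fixes $P$.
\end{enumerate}

A \emph{microstate} of size $k$ is a map $X\colon M_\sa\to(\Mat k)_\sa$ with $\nm{X(x)}\leq\nm x+1$. Let $O$ be a requirement that finitely many moments of $X$ are within a given tolerance of the corresponding moments in $M$, and let $\Gamma_k(O)$ be the set of microstates satisfying it. For a finite set $F\subset M_\sa$, the \emph{$F$-orbit distance} between $X$ and $X'$ is
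\[
\min_{u\in\mathcal U(k)}\ \max_{x\in F}\nm{X'(x)-uX(x)u^*}_2.
\]
Write $\kappa_{F,\eps}(k,O)$ for the least number of open $\eps$-balls for this distance which cover $\Gamma_k(O)$.

\begin{definition}
For a von Neumann subalgebra $Q\subset M$, put
\[
h_\eps(F)=\inf_O\limsup_{k\to\infty}k^{-2}\log \kappa_{F,\eps}(k,O),\qquad
h(Q:M)=\sup_{F\subset Q_\sa,\ \eps>0}h_\eps(F),
\]
and $h(M)=h(M:M)$.
\end{definition}

The same numbers result if $Q_\sa$ and $M_\sa$ are replaced by generating sets. This, and the following properties, can be found in \cite{Hayes1}; see \cite{HJK1} for the formulation using orbits. If $M$ does not embed in $R^\omega$, all these entropies are $-\infty$, and that case is excluded from now on.
\begin{enumerate}[(H1)]
\item $0\leq h(Q:M)\leq h(Q)$, and $h(Q:M)=0$ if $Q$ is amenable.
\item $h(Q_1\vee Q_2:M)\leq h(Q_1:M)+h(Q_2:M)$ if $Q_1\cap Q_2$ is diffuse.
\item $h(\bigvee_kQ_k:M)=\sup_kh(Q_k:M)$ for an increasing sequence $(Q_k)$.
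\end{enumerate}

Let $R\subset M$ be an irreducible hyperfinite subfactor.

\begin{definition}
Let $D\cong\Mat m$ be a subalgebra of $R$. A \emph{channel over $D$} is an element
\[
y=z+S\in M*\F,\qquad S=mE_{D'}(s),
\]
where the \emph{input} $z\in D'\cap M$ is self-adjoint and $s$ is one of the semicircular generators of $\F$. Its \emph{capacity} is
\[
\capa(y)=\frac1{2m^2}\log(1+\nm z_2^2).
\]
A \emph{family of channels} $Y$ is a finite collection of channels, possibly over different matrix algebras, which use distinct generators $s$. Its capacity $\capa(Y)$ is the sum of their capacities.
\end{definition}

By (F2), the noise $S$ is a semicircular element which commutes with $D$ and is free from $D'\cap M$. An element $z+\sqrt\sigma S$ will be regarded as the channel with input $z/\sqrt\sigma$. The next lemma is an application of the converse to Shannon's coding theorem. It is the only place where matrices are used directly.

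\begin{lemma}\label{Capacity}
Let $R\subset Q\subset M$, let $Y$ be a possibly empty family of channels, and let $F\subset M_\sa$ be finite. If each $x\in F$ is at distance less than $\eps$ from $W^*(Q,Y)$, then
\[
h_{4\eps}(F)\leq h(Q:M)+\capa(Y).
\]
\end{lemma}
\begin{proof}
Assume that $h=h(Q:M)$ is finite. Write the channels as $y_i=E_{D_i'}(z_i+m_is_i)$. Choose a finite set $G\subset Q_\sa$, containing the real and imaginary parts of matrix units for each $D_i$, and polynomials $p_x$ with $\nm{x-p_x(G,Y)}_2<\eps$ for $x\in F$. Take $\eta>0$ small, then $O$ sufficiently restrictive, and then $k$ large.

Let $\Omega$ be a maximal subset of $\Gamma_k(O)$ whose $F$-orbit distances are at least $4\eps$, so that $\kappa_{F,4\eps}(k,O)\leq|\Omega|$. The set $\Gamma_k(O)$ is covered by $e^{(h+\eta)k^2}$ balls of radius $\eta$ for the $G$-orbit distance. After conjugating the points of $\Omega$ by unitaries, we therefore find $\Omega'\subset\Omega$ and $X_0\in\Omega'$ with
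\[
|\Omega'|\geq e^{-(h+\eta)k^2}|\Omega|,\qquad |X(G)-X_0(G)|<2\eta\quad(X\in\Omega').
\]
Within $\eta$ of the approximate matrix units for $D_i$ given by $X_0$ there are exact, possibly non-unital, matrix units. With these, the formula for $E_{D_i'}$ defines an orthogonal projection $\Pi_i$ on $(\Mat k)_\sa$ of real rank at most $k^2/m_i^2$.

Choose $X\in\Omega'$ uniformly at random, let $H_i$ be independent normalised GUE matrices, and put $\hat y_i=\Pi_i(X(z_i)+m_iH_i)$. With probability tending to $1$ as $k\to\infty$,
\[
\nm{X(x)-p_x(X_0(G),\hat y)}_2<2\eps\qquad(x\in F).
\]
Indeed, replacing $X_0(G)$ and the exact matrix units by the corresponding values of $X$ causes an error $O(\eta)$ when all $\nm{H_i}\leq3$. The resulting expression is controlled by asymptotic freeness, which holds uniformly for bounded deterministic matrices.

Thus $X$ can be recovered from $\hat y$ with probability tending to $1$. The noise in $\hat y_i$ has variance $m_i^2/k^2$ in each coordinate, and the signal has squared norm at most $\nm{z_i}_2^2+\eta$. Fano's inequality and the capacity bound for Gaussian channels \cite{CT} give
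\[
(1-o(1))\log|\Omega'|\leq\log2+\sum_i\frac{k^2}{2m_i^2}\log(1+\nm{z_i}_2^2+\eta).
\]
Since $\eta$ was arbitrarily small, the lemma follows.
\end{proof}

\section{The quantisation theorem}\label{Quant}

In this section an element is approximated by a function of a tuple in a corner, that tuple by a function of a tuple in a smaller corner, and so on. At each step the total dimension of the tuple is roughly halved, while the logarithm of the precision needed is roughly doubled. The capacity required then stays bounded.

The following result is proved in \cite[Sections 2 and 3]{OAiso}. Let $G$ be a free group of finite rank at least $3$, and let $C$ be a Haar unitary free from $\mathcal LG$. For finitely supported $f\colon G\to\mathbb R$, the element $s(f)=\sum_gf(g)\,g(\arg C)g^{-1}$ has norm at most $3\pi\nm f_2$. Let $d_{gg'}=d_g+\lambda(g)d_{g'}$ be a cocycle with finitely supported real values. Then there is a group of automorphisms $\beta_t$ of $\mathcal LG*W^*(C)$, fixing $C$, with $\frac{d}{dt}\beta_t(g)=i\beta_t(s(d_g)g)$. Integration gives
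\begin{equation}\label{Flow}
\nm{\beta_1(g)-g}\leq3\pi\nm{d_g}_2,\qquad \nm{\beta_1(g)-Cg}\leq3\pi\nm{d_g-\delta_e}_2\qquad(g\in G).
\end{equation}

Fix $r,\nu\in\mathbb N$ and put $n=\nu^2$. For unitaries $u=(u_0,\dots,u_r)$ and $a=(a_{ilt},a'_{ilt})$, define
\[
w_i(u)=\prod_{t=1}^n\prod_{l=0}^r a_{ilt}\,u_l\,a'_{ilt}\,u_l^{-1}\qquad(1\leq i\leq r).
\]

\begin{lemma}\label{Words}
Suppose that $a$ is a free family of Haar unitaries.
\begin{enumerate}[(i)]
\item If $u$ and $u'$ are tuples of unitaries and $W^*(u,u')$ is free from $W^*(a)$, then $|w(u)-w(u')|\leq\nu\sqrt{2r+2}\,|u-u'|$.
\item If $(u,a,C_1,\dots,C_r)$ is a free family of Haar unitaries, then the algebra it generates contains a tuple $u'$ such that $(u',a)$ is a free family of Haar unitaries and
\[
\nm{u_l'-u_l}_2,\ \ \nm{w_i(u')-C_iw_i(u)}_2\ \leq\ 15\pi r^{3/2}/\nu\qquad\text{for all }l,i.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
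(i) If a Haar unitary $b$ is free from $W^*(y,z)$, then $\tau(ybzb^*)=\tau(y)\tau(z)$. Each entry of $a$ occurs at most once in $w_i$, so repeated use of this identity gives
\[
\tau(w_i(u)w_i(u')^*)=\prod_{l=0}^r|\tau(u_lu_l'^*)|^{2n}.
\]
Now use $1-|\tau(u_lu_l'^*)|^2\leq\nm{u_l-u_l'}_2^2$.

(ii) Let $G$ be the free group on $(u,a)$. For the cocycle which vanishes on $a$ and takes the value $f_l$ at $u_l$,
\[
d_{w_i}=(Tf)_i:=\sum_{l=0}^r\sum_{p\in P_{il}}\pm\lambda(p)f_l .
\]
Here $P_{il}$ consists of the $2n$ prefixes of $w_i$ which end in $a_{ilt}$ or in $a'_{ilt}u_l^{-1}$. Each successive prefix contains exactly one new letter of $a$, so all these prefixes, together with $u$, form a free basis of $G$. Let $E_p$ be the projection onto the reduced words in this basis which begin with $p$.

In $(T^*\xi)_l=\sum_i\sum_{p\in P_{il}}\pm\lambda(p^{-1})\xi_i$, split $\xi_i$ as $(1-E_p)\xi_i+E_p\xi_i$. The operators $\lambda(p^{-1})(1-E_p)$ have orthogonal ranges, so the first part of $T^*\xi$ has squared norm at least $(2n(r+1)-1)\nm\xi_2^2$. Each coordinate of the second part is a sum of $2nr$ terms, and the $E_p$ are mutually orthogonal. By the Cauchy--Schwarz inequality this part has squared norm at most $2nr\nm\xi_2^2$. Hence
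\[
\nm{T^*\xi}_2\geq\left(\sqrt{2n(r+1)-1}-\sqrt{2nr}\right)\nm\xi_2\geq\frac{\nu}{4\sqrt r}\nm\xi_2 .
\]

So $T$ has a right inverse of norm at most $4\sqrt r/\nu$ on the real $\ell^2$ spaces. For each $i$, choose a finitely supported real $f$ with $\nm f_2\leq5\sqrt r/\nu$, such that $Tf$ is within $1/\nu$ of the vector with $\delta_e$ in position $i$ and $0$ elsewhere. Let $\beta^{(i)}$ be the corresponding automorphism $\beta_1$ for $C=C_i$, extended so as to fix the other $C_j$. By (\ref{Flow}) it fixes $a$ and moves each $u_l$ by at most $15\pi\sqrt r/\nu$. Up to errors of $3\pi/\nu$, it sends $w_i$ to $C_iw_i$ and fixes the other $w_j$. Take $u'=\beta^{(1)}\cdots\beta^{(r)}(u)$.
\end{proof}

Now let $r=2k$ and $K=2000k^2$. Let $\C=\Mat2\otimes W^*(a,b,c)$, where $a$, $b=(b_0,\dots,b_r)$ and $c=(c_1,\dots,c_r)$ form a free family of Haar unitaries. In any algebra containing $\C$, define a \emph{decoder} $\Psi$ on $(2k+1)$-tuples $x'$ of self-adjoint elements commuting with $\Mat2$, as follows. Put $u'_l=\exp(ix'_l)$, index the $4k$ unitaries
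\[
b_1^*u_1',\dots,b_r^*u_r',\quad c_1^*w_1(u'),\dots,c_r^*w_r(u')
\]
as $t_{j\alpha}$ with $1\leq j\leq k$ and $1\leq\alpha\leq4$, and set
\[
\Psi(x')_j=\pi\sum_{\alpha=1}^4v_\alpha\operatorname{Re}t_{j\alpha}.
\]
The entries of $\Psi(x')$ are self-adjoint and have norm at most $4\pi$. Counting letters gives
\begin{equation}\label{Worst}
|\Psi(x')-\Psi(x'')|\leq(K\nu)^2|x'-x''|.
\end{equation}
The definition and this estimate also make sense when $a,b,c$ are arbitrary unitaries commuting with $\Mat2$. Lemma \ref{Words}(i) gives the better estimate
\begin{equation}\label{Typical}
|\Psi(x')-\Psi(x'')|\leq K\nu|x'-x''|\quad\text{if $W^*(x',x'')$ is free from $W^*(a)$.}
\end{equation}

\begin{lemma}\label{Encoder}
Let $x$ be a $k$-tuple of self-adjoint elements of norm at most $\pi$ which is free from $\C$. There is a $(2k+1)$-tuple $\Theta(x)$ of self-adjoint elements of norm at most $\pi$ in $\Mat2'\cap W^*(x,\C)$, free from $W^*(a)$, with
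\[
|\Psi(\Theta(x))-x|\leq K/(2\nu).
\]
Moreover, $\Theta(x)$ is approximated in $\nm\cdot_2$ by polynomials in $x$ and $\C$, uniformly in $x$.
\end{lemma}
\begin{proof}
Write $x_j=\pi\sum_\alpha v_\alpha\operatorname{Re}t_{j\alpha}$, where $t_{j\alpha}=\exp(i\arccos(E_{\Mat2'}(v_\alpha x_j)/\pi))$. These unitaries generate an algebra which is free from $W^*(a,b,c)$. List them, in the order used above, as $y_1,\dots,y_r,z_1,\dots,z_r$, and put $y_0=1$. Define
\[
u_l=b_ly_l,\qquad C_i=c_iz_iw_i(u)^*.
\]
Then $(u,a,C)$ is a free family of Haar unitaries. Let $u'$ be given by Lemma \ref{Words}(ii) and put $\Theta(x)=\arg u'$. The unitaries $b_l^*u_l'$ and $c_i^*w_i(u')$ are within $15\pi r^{3/2}/\nu$ of $y_l$ and $z_i$. So the error in decoding is at most $30\pi^2r^{3/2}/\nu\leq K/(2\nu)$. The last assertion holds because $\Theta(x)$ is a fixed tuple in the free group factor $W^*(u,a,C)$.
\end{proof}

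\begin{theorem}[The quantisation theorem]\label{Quantisation}
There is a universal constant $C_0$ with the following property. Let $D\cong\Mat m$ be a subalgebra of $R$, let $x\in D'\cap M$ be self-adjoint with $\nm x\leq\pi$, and let $0<\delta\leq1/2$. Then there is a self-adjoint $\tilde x\in D'\cap M$ with $\nm{x-\tilde x}_2\leq\delta$ and
\[
h(W^*(Q,\tilde x):M)\leq h(Q:M)+C_0m^{-2}\log(1/\delta)
\]
whenever $R\subset Q\subset M$.
\end{theorem}
\begin{proof}
Put $k_j=2^{j+1}-1$, so that $k_0=1$ and $k_j=2k_{j-1}+1$. Put $K_j=2000k_{j-1}^2$ and $\Lambda_0=1$, and define
\[
\nu_j=\left\lceil 2^jK_j\Lambda_{j-1}\Lambda_{\lfloor j/2\rfloor}/\delta\right\rceil,\qquad \Lambda_j=K_j\nu_j\Lambda_{j-1}.
\]
The numbers $\mu_j=2^{-j}\log\Lambda_j$ increase and satisfy
\[
\mu_j\leq(1+2^{-j/2})\mu_{j-1}+O(j2^{-j}\log(1/\delta)).
\]
Hence $\sup_j\mu_j=O(\log(1/\delta))$. Let $\C_j$, $\Psi_j$ and $\Theta_j$ be the objects above for $k=k_{j-1}$ and $\nu=\nu_j$.

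Start with $D_0=D$ and $x_0=x$. Suppose that $D_{j-1}\subset R$ is a matrix algebra of size $2^{j-1}m$, and that $x_{j-1}$ is a $k_{j-1}$-tuple in $N_{j-1}=D_{j-1}'\cap M$. By (F1) there is a copy of $\C_j$ in $(R\cap N_{j-1})^\omega$ which is free from $N_{j-1}$. Represent its matrix units by a sequence of matrix units in $R\cap N_{j-1}$. Represent $a,b,c$ by unitaries in $R\cap N_{j-1}$, and $\Theta_j(x_{j-1})$ by self-adjoint elements of $N_{j-1}$ of norm at most $\pi$, all commuting with these matrix units. A choice of index $n_j$ in these sequences determines $D_j=D_{j-1}\otimes\Mat2$, a tuple $x_j$ in $N_j$, and a decoder $\Psi_j$ with coefficients in $R$. The data at level $j$ are thus functions of $(n_1,\dots,n_j)$.

Fix $j\geq1$ and put $i=\lfloor j/2\rfloor$. Let $S$ be a semicircular $k_{j-1}$-tuple which commutes with $D_{j-1}$ and is free from $N_{j-1}$. Let $\Delta_j(n_1,\dots,n_j)$ be the larger of the two numbers
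\[
|\Psi_{i+1}\cdots\Psi_{j-1}(x')-\Psi_{i+1}\cdots\Psi_{j-1}(x_{j-1})|,\qquad x'=\Psi_j(x_j)\ \text{ or }\ x'=x_{j-1}+S/\nu_j .
\]
We claim that, for all $n_1,\dots,n_i$,
\begin{equation}\label{Window}
\lim_{n_{i+1}\to\omega}\cdots\lim_{n_j\to\omega}\Delta_j<\frac{K_j\Lambda_{j-1}}{\nu_j\Lambda_i}.
\end{equation}

Work in the ultraproduct defined by this iterated limit. For $i\leq l\leq j$, let $\N_l$ be the ultraproduct of the algebras $N_l$ over the indices $n_{i+1},\dots,n_l$ only. For $l>i$, the algebra $\C_l$ is free from $\N_{l-1}$, and $x_l=\Theta_l(x_{l-1})$ by the uniformity in Lemma \ref{Encoder}. In particular $|x'-x_{j-1}|<K_j/\nu_j$ for both choices of $x'$.

Let $\C_{>l}=W^*(\C_{l+1},\dots,\C_j)$, with $S$ in place of $\C_j$ for the second choice of $x'$. Then $\C_{>l}$ is free from $\N_l$. This is clear for $l=j-1$. If it holds for $l+1$, then $\Mat2\otimes\C_{>l+1}$ is free from $\N_l*\C_{l+1}\subset\Mat2\otimes\N_{l+1}$ with amalgamation over $\Mat2\subset\C_{l+1}$, and so it holds for $l$. For $i<l<j$, the tuple $x_l$ and the unitaries $a$ of level $l$ are free and lie in $\N_l$. So these unitaries are free from $W^*(x_l,\C_{>l})$, which contains both arguments of $\Psi_l$ in the definition of $\Delta_j$. Therefore (\ref{Typical}) applies at each of these levels, and (\ref{Window}) follows.

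Now choose $n_1,n_2,\dots$ in turn. At step $l$, require that (\ref{Window}) remains true, with $n_l$ fixed and the corresponding limit omitted, for every $j$ with $\lfloor j/2\rfloor<l\leq j$. There are finitely many such $j$, and each requirement holds on a set of $n_l$ belonging to $\omega$. In the end $\Delta_j<K_j\Lambda_{j-1}/(\nu_j\Lambda_i)$ for all $j$.

By (\ref{Worst}), the map $\Psi_1\cdots\Psi_i$ has Lipschitz constant at most $\Lambda_i^2$, and $\Lambda_i^2\Delta_j\leq2^{-j}\delta$. So, with $y_j=\Psi_1\cdots\Psi_j(x_j)$,
\[
\nm{y_j-y_{j-1}}_2\leq2^{-j}\delta,\qquad \nm{\Psi_1\cdots\Psi_{j-1}(x_{j-1}+S/\nu_j)-y_{j-1}}_2\leq2^{-j}\delta .
\]
The bounded sequence $(y_j)$ converges to a self-adjoint $\tilde x\in D'\cap M$ within $\delta$ of $y_0=x$. Moreover $\tilde x$ is within $2^{2-j}\delta$ of $W^*(R,Y_j)$, where $Y_j=\nu_jx_{j-1}+S$ is a family of channels with
\[
\capa(Y_j)\leq\frac{k_{j-1}}{2\cdot4^{j-1}m^2}\log(1+\pi^2\nu_j^2)\leq\frac{4\mu_j}{m^2}.
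\]
It follows that the distance from any element of $W^*(Q,\tilde x)$ to $W^*(Q,Y_j)$ tends to $0$. Lemma \ref{Capacity} completes the proof.
\end{proof}

\section{Consequences of quantisation}\label{Conseq}

The first deduction provides an unlimited supply of entropy increments, even when $h(M)$ is finite.

\begin{corollary}\label{Step}
If $R\subset Q\subset M$ and $h(Q:M)<h(M)$, then there is a subfactor $P\supset Q$ of $M$ with
\[
h(Q:M)<h(P:M)<h(M).
\]
\end{corollary}
\begin{proof}
Choose a finite set $F$ of self-adjoint contractions and $0<\eps<1$ with $h_{4\eps}(F)>h(Q:M)$. Let $m$ be a power of $2$, so large that
\[
C_0m^{-2}\log(2m/\eps)<h(M)-h(Q:M).
\]
Expand each $x\in F$ as in (F2), for a copy of $\Mat m$ in $R$. Then $\nm{x_\alpha}\leq m$. Applying Theorem \ref{Quantisation} to $x_\alpha/m$ with $\delta=\eps/(2m)$ gives elements $\tilde x_\alpha$ within $\eps/2$ of $x_\alpha$. Adjoin these to $Q$ one at a time. Every $x\in F$ is within $\eps/2$ of the last algebra obtained, so by Lemma \ref{Capacity} that algebra has entropy greater than $h(Q:M)$. Let $P$ be the first algebra in the chain with this property. Then $h(P:M)<h(M)$ by the choice of $m$, and $P$ is a factor because it contains $R$.
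\end{proof}

The second allows a given subalgebra to be included at the start of the construction.

\begin{corollary}\label{Start}
Let $B\subset M$ be diffuse and let $\eta>0$. There is a subfactor $Q\supset B$ which contains an irreducible hyperfinite subfactor of $M$ and satisfies $h(Q:M)\leq h(B:M)+\eta$.
\end{corollary}
\begin{proof}
Choose powers of two $m_1<m_2<\cdots$ with $\sum_kC_0k/m_k<\eta$. Choose algebras $A_1\subset A_2\subset\dots\subset B$, where $A_k$ is spanned by $m_k$ orthogonal projections of equal trace. We construct subfactors $R=Q_1\subset Q_2\subset\cdots$ and unitaries $w_k\in M$ with
\[
w_kA_kw_k^*\subset Q_k,\quad\nm{w_{k+1}-w_k}_2\leq2^{-k},\quad h(Q_{k+1}:M)\leq h(Q_k:M)+\frac{C_0k}{m_k}.
\]

The existence of $w_1$ is clear. Given $Q_k$ and $w_k$, let $p_i$ be the minimal projections of $w_kA_kw_k^*$. Since $Q_k$ is a \IIi factor, there is a unitary $v=\sum_iv_i$, with $v_i\in p_iMp_i$, such that $v^*w_kA_{k+1}w_k^*v\subset Q_k$. Take $D\cong\Mat{m_k}$ in $R$ and partial isometries $t_i\in Q_k$ from a minimal projection of $D$ to $p_i$. Then $v_i=t_i\exp(\sqrt{-1}\,x_i)t_i^*$ for self-adjoint elements $x_i\in D'\cap M$ of norm at most $\pi$. Replace each $x_i$ by the element given by Theorem \ref{Quantisation} for $\delta=2^{-k}$. This produces a unitary $\tilde v$ within $2^{-k}$ of $v$. Then $Q_{k+1}=W^*(Q_k,\tilde v)$ and $w_{k+1}=\tilde vv^*w_k$ have the required properties.

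Let $w=\lim w_k$ and $Q_\infty=w^*(\bigvee_kQ_k)w$. This algebra contains $w^*Rw$ and the diffuse algebra $\bigvee_kA_k\subset B$, and $h(Q_\infty:M)\leq\eta$ by (H1) and (H3). By (H2), we may take $Q=Q_\infty\vee B$.
\end{proof}

\section{Semicircular elements}\label{Semi}

The first lemma converts an approximate integration by parts formula into exact freeness. Its method is the time reversal of Brownian motion, used classically by F\"ollmer \cite{Follmer}. For free versions of time reversal and of L\'evy's characterisation see \cite{BCG,Dab}. A direct proof is included.

\begin{lemma}\label{Reversal}
Let $A\subset N$ be tracial von Neumann algebras, let $z\in N$ be self-adjoint, and let $0<\sigma<1$. Let $S$ be a semicircular element free from $N$ and put $y=z+\sqrt\sigma S$. Then $W^*(A,y)*\F$ contains a semicircular element $Z$, free from $A$, which satisfies
\[
\nm{Z-z}_2\leq2\sqrt\sigma+\nm{E[z-S/\sqrt\sigma\mid A,y]}_2
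\]
in $N*W^*(S)*\F$.
\end{lemma}
\begin{proof}
Let $(S_t)_{t\geq\sigma}$ be a free Brownian motion with $S_\sigma=\sqrt\sigma S$ and with increments in $\F$. Put
\[
y_t=z+S_t,\qquad A_t=W^*(A,\ y_r:r\geq t),\qquad\xi_t=E[S_t/t\mid A_t].
\]
For $r\leq t$, the element $S_r-(r/t)S_t$ is free from $A_t$, so $E[S_r\mid A_t]=r\xi_t$. Hence
\[
e_t:=E[S_\sigma/\sigma-z\mid A_t]=(1+t)\xi_t-y_t .
\]
The elements $e_t$ are uniformly bounded, and $\nm{e_t}_2\leq\nm{e_\sigma}_2$. The last norm is the one in the statement, since $\F$ is free from $W^*(N,S)$. Define
\[
Z_t=\frac{y_t}{1+t}+\int_t^\infty\frac{e_r}{(1+r)^2}\,dr\in A_t .
\]
This is norm continuous in $t$ and tends to $0$ at infinity. Fix $t>\sigma$ and put $\Delta=Z_{t-h}-Z_t$ for small $h>0$. Then $\Delta=-(S_t-S_{t-h})/(1+t)+O(h)$ in norm, and
\[
E[\Delta\mid A_t]=\frac{y_t-h\xi_t}{1+t-h}-\frac{y_t}{1+t}+\frac{h\,e_t}{(1+t)(1+t-h)}=0 .
\]

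Let $S'$ be another free Brownian motion, free from everything so far, and put $v(t)=(1+\sigma)^{-1}-(1+t)^{-1}$. For a polynomial $p$ with coefficients in $A$, let $\phi(t)=\tau(p(Z_t+S'_{v(t)}))$. With $W=Z_t+S'_{v(t-h)}$ and $\Delta'=S'_{v(t)}-S'_{v(t-h)}$,
\[
\phi(t-h)=\tau(p(W+\Delta)),\qquad\phi(t)=\tau(p(W+\Delta')).
\]
Expand both expressions. The linear terms vanish, and those of degree three or more are $O(h^{3/2})$. The quadratic terms have the form $\tau(a\Delta b\Delta)$ and $\tau(a\Delta'b\Delta')$, where $a$ and $b$ are polynomials in $A$ and $W$. Both equal $h(1+t)^{-2}\tau(a)\tau(b)+o(h)$. This is immediate for $\Delta'$. For $\Delta$, replace $a$ and $b$ by their expectations onto the algebra generated by $N$, $S$, $S'$ and the increments of $(S_r)$ outside $[t-h,t]$. That algebra is free from $S_t-S_{t-h}$. The replacement moves $a$ and $b$ by $o(1)$ in $\nm\cdot_2$, while $\nm\Delta^2=O(h)$.

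So $\phi$ is continuous with zero left derivative, and is therefore constant. Comparing $t=\sigma$ with $t\to\infty$ shows that $Z=\sqrt{1+\sigma}\,Z_\sigma$ is semicircular and free from $A$. Finally, $(1+\sigma)Z_\sigma$ is within $\sqrt\sigma$ of $Z$ and within $\nm{e_\sigma}_2$ of $y$.
\end{proof}

For the rest of the section, let $R\subset Q\subset P\subset M$ with $h(Q:M)<h(P:M)$. All channels have inputs in $P$.

\begin{lemma}\label{Unpredictable}
There is a self-adjoint $x\in P$ with $\nm x_2=1$ such that
\[
\theta(c):=\sup\left\{\nm{E[x\mid Q,Y]}_2:\capa(Y)\leq c\right\}
\]
tends to $0$ as $c\to0$.
\end{lemma}
\begin{proof}
Let $P_0$ consist of those elements of $P$ which can be approximated arbitrarily well from algebras $W^*(Q,Y)$ with $\capa(Y)$ arbitrarily small. Families of channels can be combined, and conditional expectations provide bounded approximations, so $P_0$ is a von Neumann algebra. Lemma \ref{Capacity} gives $h(P_0:M)\leq h(Q:M)$, so $P_0\neq P$. Take a self-adjoint $x\in P$ orthogonal to $P_0$ with $\nm x_2=1$.

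Suppose that $\theta$ does not tend to $0$. Then there are $\eps>0$ and families $Y_n$, using disjoint sets of generators of $\F$, such that $\capa(Y_n)\leq2^{-n}$ and $f_n=E[x\mid Q,Y_n]$ satisfies $\ip{f_n}x\geq\eps$. The vectors $f_n-E_P(f_n)$ are mutually orthogonal, so any weak limit point $f$ of $(f_n)$ lies in $P$. It is a limit in $\nm\cdot_2$ of convex combinations of each tail of the sequence, so $f\in P_0$. This contradicts $\ip fx\geq\eps$.
\end{proof}

The next result is a central limit theorem for the matrix coefficients of $x$, strong enough for use in Lemma \ref{Reversal}. No independence of these coefficients is available. In its place we condition on some preliminary observations, an idea familiar from the pinning lemma of \cite{Montanari}.

\begin{proposition}\label{Extract}
For each $0<\sigma<1$ there are $c>0$ and $l\in\mathbb N$ such that the following holds for all sufficiently large powers of two $m$. Let $D\cong\Mat m$ be a subalgebra of $R$, let $N=D'\cap P$, and let $Y$ be a family of channels over $D$ with $\capa(Y)\leq c$. Put $A=W^*(D'\cap Q,Y)$. Then there is a self-adjoint $z\in N$ with $\nm z_2\leq m\sqrt l$ and
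\[
\nm{E[z-S/\sqrt\sigma\mid A,\ z+\sqrt\sigma S]}_2\leq\sqrt\sigma ,
\]
where $S$ is a semicircular element free from $\N=W^*(N,Y)$.
\end{proposition}
\begin{proof}
Let $x$ and $\theta$ be as in Lemma \ref{Unpredictable}, and put $\eta=\sigma/10$. Choose in turn $c>0$, a negative power of two $\rho$, and integers $l$ and $L$, with
\[
3\theta(3c)\leq\eta^2,\qquad\rho\leq c\sigma,\qquad\sqrt l\geq8/(\rho\eta),\qquad L=l\lceil(\rho\eta)^{-2}\rceil .
\]
Let $x_\alpha\in N$ be the coefficients of $x$ from (F2), and write $x(g)=m^{-1}\sum_\alpha g_\alpha x_\alpha$ for $g\in\{-1,0,1\}^{m^2}$. Then $\nm{x(g)}_2\leq m$. Let $g_0,\dots,g_L$ be independent and uniformly distributed in $\{\pm1\}^{m^2}$. Let $S_0,\dots,S_L$ be a semicircular family free from $\N$, and put
\[
y_i=x(g_i)+\sqrt\sigma S_i .
\]
Traces and norms now include an average over the random choices, so that $\nm{x(g_i)}_2=1$. Conditional expectations are taken separately for each outcome.

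Let $E_0$ be the expectation onto $W^*(\N,S_1,\dots,S_L)$. Let $H_k$ be the Hilbert space of random elements of $L^2(W^*(A,y_0,\dots,y_k))$, with the equivalent inner product
\[
[f,f']=\ip f{f'}+\rho^{-2}\ip{f-E_0f}{f'} .
\]
Define $f_k\in H_k$ by requiring $[f_k,f]=\ip{x(g_0)}f$ for all $f\in H_k$, and put
\[
V_k=[f_k,f_k]=\ip{x(g_0)}{f_k}\leq1 .
\]
For $k\leq k'$, the vector $f_k$ is the projection of $f_{k'}$ onto $H_k$ for this inner product. Hence $[f_{k'}-f_k,f_{k'}-f_k]=V_{k'}-V_k$. By uniqueness, $f_k$ depends only on $g_0,\dots,g_k$, and it changes sign under the symmetry $(g_0,S_0)\mapsto(-g_0,-S_0)$.

\smallskip\noindent\emph{Step 1: $V_k\leq\eta^2$ for all $k\leq L$.} We use $f_k$ to predict $x$ from channels of small capacity. Put $n=\rho^{-2}$. For $1\leq i\leq n$, choose independently a uniformly random set $I_i$ of $\rho m^2$ indices $\alpha$, and a vector $g_i'$ which vanishes on $I_i$ and has independent random signs elsewhere. With new semicircular elements, form the channels
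\[
y'_\alpha=x_\alpha+\sqrt{\sigma/(2\rho)}\,S'_\alpha\quad(1\leq\alpha\leq m^2),\qquad y''_i=x(g_i')+\sqrt{\sigma/2}\,S''_i\quad(1\leq i\leq n).
\]
The $y'_\alpha$ have total capacity at most $\rho/\sigma\leq c$. Each $y_i''$ and each $y_i$ has capacity $O(m^{-2}\log m)$. So for large $m$, the family $Y^+$ consisting of $Y$, $y_1,\dots,y_k$, the $y'_\alpha$ and the $y''_i$ has capacity at most $3c$. It does not depend on $g_0$. Averaging over $g_0$ first and using (F2) gives
\begin{equation}\label{Small}
\nm{E[x(g_0)\mid D'\cap Q,\ Y^+]}_2=\nm{E[x\mid Q,Y^+]}_2\leq\theta(3c).
\end{equation}

Let $\hat g_i$ agree with $g_0$ on $I_i$ and with $g_i'$ elsewhere. It is uniformly distributed, and
\[
y_i''+\frac1m\sum_{\alpha\in I_i}(g_0)_\alpha y'_\alpha=x(\hat g_i)+\sqrt\sigma\hat S_i ,
\]
where $\hat S_i$ is semicircular and free from $W^*(\N,S_1,\dots,S_L)$. Substituting $(\hat g_i,\hat S_i)$ for $(g_0,S_0)$ in $f_k$ therefore gives an element $\hat f_i$ of $L^2(W^*(D'\cap Q,Y^+))$.

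Write $E_0f_k=\varphi(g_0)$, suppressing $g_1,\dots,g_k$. Then $\nm\varphi_2\leq1$ and $\nm{\hat f_i-\varphi(\hat g_i)}_2\leq\rho$. The function $\varphi$ is odd, so its Walsh expansion has no constant term. Passing to the conditional mean of $\varphi(\hat g_i)$ given $g_0$ multiplies the Walsh coefficient of a non-empty set $J$ by $\mathbb P(J\subset I_i)\leq\rho$. Since the $\hat g_i$ are conditionally independent given $g_0$,
\[
\Big\|\frac1n\sum_i\varphi(\hat g_i)\Big\|_2^2\leq\rho^2+\frac1n=2\rho^2 .
\]
So $\hat f=(\rho n)^{-1}\sum_i\hat f_i$ has $\|\hat f\|_2\leq3$. On the other hand, the conditional mean of $g_0$ given $\hat g_i$ is $\rho\hat g_i$, whence
\[
\langle x(g_0),\hat f_i\rangle=\ip{x(g_0)}{\varphi(\hat g_i)}=\rho\ip{x(\hat g_i)}{\varphi(\hat g_i)}=\rho V_k .
\]
By (\ref{Small}), $V_k=\langle x(g_0),\hat f\rangle\leq3\theta(3c)\leq\eta^2$.

\smallskip\noindent\emph{Step 2: replacing the signal by a function of the noise.} Choose $k\leq L-l$ with $V_{k+l}-V_k\leq(\rho\eta)^2$. Put $b_i=\rho^{-2}(f_i-E_0f_i)$ and $b=b_k$. Then $E_0b=0$, $\nm b_2\leq1/\rho$ and $\nm{b_{k+l}-b}_2\leq\eta$. The definition of $f_{k+l}$ says that the orthogonal projection of $x(g_0)-b_{k+l}$ onto $H_{k+l}$ is $f_{k+l}$. So Step 1 gives
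\[
\nm{E[x(g_0)-b\mid A,y_0,\dots,y_{k+l}]}_2\leq2\eta .
\]
Fix values of $g_1,\dots,g_k$ for which this norm is at most $3\eta$ and $\nm b_2\leq2/\rho$.

For $j\in J=\{k+1,\dots,k+l\}$, let $b^{(j)}$ be obtained from $b$ by substituting $(g_j,S_j)$ for $(g_0,S_0)$. By exchangeability,
\[
r_j=E[x(g_j)-b^{(j)}\mid A,y_1,\dots,y_{k+l}]
\]
satisfies $\nm{r_j}_2\leq3\eta$. It is odd under $(g_j,S_j)\mapsto(-g_j,-S_j)$, and even under the same symmetry for any other index in $J$. So for any unitaries $a_j\in D'\cap R$, the vectors $a_jr_ja_j^*$ are mutually orthogonal. Put
\[
z=\frac1{\sqrt l}\sum_{j\in J}a_jx(g_j)a_j^*,\qquad S=\frac1{\sqrt l}\sum_{j\in J}a_jS_ja_j^*,\qquad\bar b=\frac1{\sqrt l}\sum_{j\in J}a_jb^{(j)}a_j^* .
\]
Then $\nm z_2=1$, and $S$ is semicircular and free from $\N$. The element $y=z+\sqrt\sigma S$ lies in $W^*(A,y_1,\dots,y_{k+l})$. Therefore
\begin{equation}\label{Residual}
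\nm{E[z-\bar b\mid A,y]}_2\leq3\eta .
\end{equation}

\smallskip\noindent\emph{Step 3: averaging.} We choose the $a_j$ so that
\begin{equation}\label{Linear}
\nm{E[\bar b\mid\N,S]-\gamma S}_2\leq4\nm b_2/\sqrt l\leq\eta
\end{equation}
for some scalar $\gamma$. For this purpose $b$ may be replaced by $E[b\mid\N,S_0]$. Decompose it by degree in the Fock space
\[
L^2(\N*W^*(S_0))=\bigoplus_{p\geq0}L^2(\N)^{\otimes(p+1)} .
\]
Its component of degree $0$ vanishes. The expectation onto $W^*(\N,S)$ replaces $a_jS_ja_j^*$ by $S/\sqrt l$ in each Wick word, and so multiplies the norm in degree $p$ by $l^{-p/2}$. Degrees $p\geq2$ thus contribute at most $\nm b_2/\sqrt l$ to $E[\bar b\mid\N,S]$.

The component of degree $1$ is $T(g_0)\#S_0$, where $T(g_0)\in L^2(\N\,\bar\otimes\,\N^{\mathrm{op}})$ and $(p\otimes q^{\mathrm{op}})\#S_0=pS_0q$. Its contribution is
\[
\Big(\frac1l\sum_{j\in J}(\operatorname{Ad}a_j\otimes\operatorname{Ad}a_j)T(g_j)\Big)\#S .
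\]
By independence, replacing each $T(g_j)$ by its mean $\bar T$ causes an error of at most $\nm b_2/\sqrt l$. Put $\gamma=(\tau\otimes\tau)(\bar T)$. The subfactor $D'\cap R$ is irreducible in $N$, and hence in $\N$. By (F1), the zero vector is a weak limit of vectors $(\operatorname{Ad}a\otimes\operatorname{Ad}a)(\bar T-\gamma)$ with $a\in\mathcal U(D'\cap R)$. So the $a_j$ can be chosen successively to make the corresponding $l$ vectors almost orthogonal, with an average of norm at most $2\nm b_2/\sqrt l$. This proves (\ref{Linear}).

Since $W^*(A,y)\subset W^*(\N,S)$, the estimates (\ref{Residual}) and (\ref{Linear}) give
\[
\nm{E[z-\gamma S\mid A,y]}_2\leq4\eta.
\]
Taking the inner product with $y$ shows that $|1-\gamma\sqrt\sigma|\leq6\eta$. Hence
\[
\nm{E[z-S/\sqrt\sigma\mid A,y]}_2\leq10\eta/\sqrt\sigma=\sqrt\sigma .
\]
Some outcome of the signs satisfies the same bound, and $\nm z_2\leq m\sqrt l$ for every outcome.
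\end{proof}

\section{The embedding theorem}\label{Embed}

Proposition \ref{Extract} cannot be applied $m^2$ times, which is what a semicircular element free from $Q$ would require, because the available capacity would be exhausted. The next lemma shows that $3m$ applications are enough to build a free Haar unitary. It plays the part of the entropy increasing factor map of Ornstein and Weiss \cite{OW}.

\begin{lemma}\label{Expand}
Let $Q=\Mat m\otimes Q_0$, and let $w_{ij}$, for $1\leq i\leq3$ and $1\leq j\leq m$, be a free family of Haar unitaries which commutes with $\Mat m$ and is free from $Q_0$. Let $(e_j)$ and $(e_j')$ be the minimal projections of $\Mat m$ for the standard basis and the Fourier basis. Put
\[
U_1=\sum_je_jw_{1j},\qquad U_2=\sum_je'_jw_{2j},\qquad U_3=\sum_je_jw_{3j}.
\]
Then $u=U_1U_2U_3$ is a Haar unitary which is free from $Q$.
\end{lemma}
\begin{proof}
Let $\Delta_1=\Delta_3=\operatorname{span}\{e_j\}$ and $\Delta_2=\operatorname{span}\{e_j'\}$, so that $U_i$ commutes with $\Delta_i$. Consider a non-empty word in the $U_i^{\pm1}$ with coefficients in $Q$. Call it reduced if $E_{\Delta_i}(q)=0$ for every subword $U_i^{\pm1}qU_i^{\mp1}$. This condition says that the diagonal entries of $q$, in the relevant basis, have trace zero. So the matrix entries of a reduced word are sums of reduced words in the free product of $Q_0$ and the $W^*(w_{ij})$, and the word has trace zero.

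It is enough to show that $q_0u^{\eps_1}q_1\cdots u^{\eps_n}q_n$ has trace zero whenever $n\geq1$, $\eps_i=\pm1$, and $\tau(q_i)=0$ at each change of sign. At a change of sign, write $q_i=q'+q''$ with $q'=E_{\Delta_1}(q_i)$. In a term containing $q'$, the two adjacent copies of $U_1^{\pm1}$ or of $U_3^{\pm1}$ cancel and leave $U_2^{\pm1}q'U_2^{\mp1}$. Here $E_{\Delta_2}(q')=\tau(q')1=0$. No copy of $U_2^{\pm1}$ is removed, so every term is a reduced word.
\end{proof}

\begin{proposition}\label{Near}
Let $R\subset Q\subset P\subset M$ with $h(Q:M)<h(P:M)$, and let $\eps>0$. Then $P*\mathcal L\mathbb Z$ contains a Haar unitary which is free from $Q$ and within $\eps$ of $P$.
\end{proposition}
\begin{proof}
Choose $0<\sigma<1$ with $18\sqrt\sigma<\eps$, and take $c$ and $l$ from Proposition \ref{Extract}. Let $m$ be a large power of $2$ satisfying
\[
\frac{3m}{2m^2}\log(1+lm^2/\sigma)\leq c .
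\]
Fix $D\cong\Mat m$ in $R$, and put $N=D'\cap P$ and $A_0=D'\cap Q$. By the choice of $m$, Proposition \ref{Extract} can be applied $3m$ times, each time with $Y$ equal to the family of channels already constructed. It gives channels $y_i=z_i+\sqrt\sigma S_i$ such that, with $A_i=W^*(A_0,y_1,\dots,y_i)$,
\[
\nm{E[z_i-S_i/\sqrt\sigma\mid A_{i-1},y_i]}_2\leq\sqrt\sigma\qquad(1\leq i\leq3m).
\]
Adjoin further free copies $\F_i$ of $\F$. Lemma \ref{Reversal} gives semicircular elements $Z_i\in A_i*\F_i$, free from $A_{i-1}$, with $\nm{Z_i-z_i}_2\leq3\sqrt\sigma$. Then $Z_i$ is also free from $A_{i-1}*\F_1*\dots*\F_{i-1}$, which contains $Z_1,\dots,Z_{i-1}$. So $(Z_i)$ is a semicircular family in $N*\F$ which is free from $A_0$.

Let $\Phi$ be the distribution function of the semicircle law. The function $t\mapsto e^{2\pi i\Phi(t)}$ has Lipschitz constant $2$. It transforms the $Z_i$ into free Haar unitaries, each within $6\sqrt\sigma$ of a unitary in $N$. Lemma \ref{Expand} gives a Haar unitary in $D\otimes(N*\F)\cong P*\F$ which is free from $Q$ and within $18\sqrt\sigma$ of $P$.

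Finally, $P*\F$ embeds in $P*\mathcal L\mathbb Z$ by a map fixing $P$. To see this, conjugate a diffuse abelian subalgebra of $P$ by the positive powers of the generator of $\mathbb Z$.
\end{proof}

\begin{theorem}[The embedding theorem]\label{Main}
Let $M$ be a separable \IIi factor, and let $B\subset M$ be a diffuse von Neumann subalgebra with $h(B:M)<h(M)$. Then $M$ contains a Haar unitary which is free from $B$. Consequently the inclusion of $B$ extends to an embedding of $B*\LF\infty$ into $M$.
\end{theorem}
\begin{proof}
By Corollary \ref{Start} there are a subfactor $Q_0\supset B$ with $h(Q_0:M)<h(M)$ and an irreducible hyperfinite subfactor $R$ of $M$ contained in $Q_0$. Corollary \ref{Step} gives subfactors $Q_0\subset Q_1\subset\dots\subset M$ for which $h(Q_k:M)$ is strictly increasing. Let $P_k=Q_k*W^*(u_k)$, where $u_k$ is a Haar unitary. By Proposition \ref{Near}, for any $\eps_k>0$ there is a trace preserving embedding $\phi_k\colon P_k\to P_{k+1}$ which is the identity on $Q_k$ and sends $u_k$ to within $\eps_k$ of $Q_{k+1}$.

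Choose the $\eps_k$ inductively. Once $\phi_0,\dots,\phi_{k-1}$ are fixed, the image of $u_0$ in $P_k$ is within $2^{-k}$ of $p(u_k)$, for some $*$-polynomial $p$ with coefficients in $Q_k$. This polynomial is Lipschitz on contractions for $\nm\cdot_2$. So for $\eps_k$ small enough, $p(\phi_k(u_k))$ is within $2^{-k}$ of $p(E_{Q_{k+1}}(\phi_k(u_k)))\in Q_{k+1}$.

In the tracial inductive limit of the $P_k$, the unitary $u_0$ is now within $2^{1-k}$ of $Q_{k+1}$ for every $k$. It therefore lies in the von Neumann algebra generated by the $Q_k$, which is canonically isomorphic to the subalgebra $\bigvee_kQ_k$ of $M$. By construction $u_0$ is a Haar unitary free from $Q_0$, and hence from $B$. The last assertion follows as at the end of the previous proof.
\end{proof}

\section{Free entropy dimension and free group factors}\label{Free}

\begin{corollary}\label{Positive}
Let $M$ be a separable \IIi factor with $h(M)>0$. Then every amenable von Neumann subalgebra of $M$ is free from some Haar unitary in $M$, and $M$ has an irreducible subfactor isomorphic to $\LF2$.
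\end{corollary}
\begin{proof}
An amenable subalgebra is contained in a diffuse amenable one, obtained by tensoring each of its matrix summands with a diffuse abelian subalgebra of the corresponding corner. So (H1) and Theorem \ref{Main} give the first statement. For the second, apply the first to an irreducible hyperfinite subfactor $R$, and recall that $R*\mathcal L\mathbb Z\cong\LF2$ \cite{Dykema}.
\end{proof}

For a finite generating set $X$, the upper free orbit dimension $\mathcal K_2(X)$ of \cite{HS} is formed from the same covering numbers as $h(M)$, and it is positive precisely when $h(M)>0$. The inequality $\delta_0(X)\leq1+\mathcal K_1(X)$, recalled in \cite[Section 8]{DSSW}, shows that $\delta_0(X)>1$ forces $h(M)=\infty$. This last condition says that $M$ is not strongly $1$-bounded \cite{Hayes1}. In these terms the results read as follows.

\begin{corollary}
Let $X$ be a finite generating set for a \IIi factor $M$.
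\begin{enumerate}[(i)]
\item If $\mathcal K_2(X)>0$, then $M$ contains $\LF2$.
\item If $\delta_0(X)>1$, then $M$ contains $B*\LF\infty$, by an embedding extending the inclusion, for every diffuse subalgebra $B\subset M$ with $h(B)<\infty$.
\end{enumerate}
\end{corollary}

The free group factors have infinite entropy, so Corollary \ref{Positive} contains Popa's conjecture.

\begin{corollary}
Let $2\leq n\leq\infty$. For every amenable von Neumann subalgebra $B\subset\LF n$, there is a Haar unitary in $\LF n$ which is free from $B$.
\end{corollary}

The final application uses the theorem at full strength, since the entropy involved is not known to be infinite. Hayes \cite{Hayes2} showed that a strong convergence statement for tensor products of random matrices, proved in \cite{BC,BoC}, implies that $h(N:\LF2)>0$ for every non-amenable subalgebra $N\subset\LF2$. See also \cite{HJK2}.

\begin{corollary}
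Every subfactor of $\LF2$ is either hyperfinite or contains a copy of $\LF2$. More generally, every von Neumann subalgebra of $\LF2$ with no amenable direct summand contains a copy of $\LF2$.
\end{corollary}
\begin{proof}
A subfactor $N$ which is not hyperfinite is non-amenable. So $h(N)\geq h(N:\LF2)>0$, and Corollary \ref{Positive} applies to $N$. A subalgebra with no amenable direct summand has atomic centre, since $\LF2$ is solid \cite{Ozawa}. Each of its summands is a non-amenable subfactor of a corner of $\LF2$. Such a corner is an interpolated free group factor, and so embeds unitally in $\LF2$ \cite{Dykema}. Thus each summand contains $\LF2$, and the diagonal embedding finishes the proof.
\end{proof}

By Corollary \ref{Positive}, a separable \IIi factor contains $\LF2$ if and only if it has a subfactor of positive entropy. What is left of von Neumann's problem for factors can therefore be stated without reference to freeness.

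\begin{question}
Does every non-amenable \IIi factor have a separable subfactor $N$ with $h(N)>0$?
\end{question}

\end{document}
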